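\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,enumerate,array}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Z}{\mathcal Z}
\newcommand{\OO}{\mathsf O}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Non-Uniqueness below the Energy Space]
{Sharpness of the Energy Space for the Defocusing Cubic Half-Wave Equation: Non-Uniqueness with or without a Point Interaction}
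\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the energy space is the exact Sobolev threshold for uniqueness for the defocusing cubic half-wave equation on the line. For every $s<1/2$ there are arbitrarily small data in $H^s$ that have uncountably many solutions in $C([0,T];H^s)$. There is no external force, the solutions conserve mass, and each of them is a strong limit of smooth solutions. The result holds for the free equation and for a renormalized point interaction of any strength. The proof builds an infinite chain of resonant amplifiers, which communicate through the nonlocal tail of the half-wave propagator.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the initial value problem
\begin{equation}\label{eq:main}
 \left\{
 \begin{array}{@{}l@{}}
  i\partial_t u=|D|_\alpha u+|u|^{2}u,\\
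  u(0,x)=u_0(x),
 \end{array}
 \right.
 \qquad (t,x)\in[0,T]\times\R ,
\end{equation}
where $\alpha\in\R\cup\{\infty\}$. The operator $|D|_\infty=|D|$ is the Fourier multiplier with symbol $|\xi|$. For real $\alpha$, the operator $|D|_\alpha$ is the self-adjoint half-wave operator with a renormalized point interaction at the origin. With $G_\lambda=(|D|+\lambda)^{-1}\delta_0$, its resolvent is
\[
 (|D|_\alpha+\lambda)^{-1}f=(|D|+\lambda)^{-1}f
 +\frac{\langle G_\lambda,f\rangle}{\alpha+\pi^{-1}\log\lambda}\,G_\lambda ,
 \qquad \lambda>0,\quad \lambda\ne e^{-\pi\alpha};
\]
see \cite[Lemma~2.1]{JW}. Since $G_\lambda$ is even, the groups $e^{-it|D|_\alpha}$ and $e^{-it|D|}$ agree on odd functions. The energy space is $H^{1/2}(\R)$ in the free case and $X_\alpha=H^{1/2}(\R)\dotplus\operatorname{span}\{G_\lambda\}$ otherwise. Both are contained in $H^s(\R)$ for every $s<1/2$.

Uniqueness in the energy space is known. For the free equation it follows from an argument of Yudovich type; see Krieger, Lenzmann and Rapha\"el \cite[Appendix~D]{KLR}, G\'erard and Grellier \cite{GG12} and Pocovnicu \cite{Po13}. Ju and Wei \cite{JW} recently proved unconditional uniqueness in $X_\alpha$, using Kato smoothing and an Osgood inequality. The papers \cite{KLR,JW} treat the focusing equation, but their uniqueness proofs do not use the sign of the nonlinearity. Each of these arguments closes with no room to spare, and it is natural to ask whether this reflects the equation or only the method.

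The usual heuristics suggest that there is room. The free equation is scaling critical in $L^2$, and the cubic term is integrable as soon as $u\in H^{1/6}$. The resonant model of the equation is the cubic Szeg\H{o} equation \cite{GG10}, whose flow on the circle extends continuously to $L^2$ by a theorem of G\'erard and Pushnitski \cite{GP}. In the other direction, Choffrut and Pocovnicu \cite{CP} proved norm inflation for $s<0$ and failure of uniform continuity of the flow for $0<s<1/2$; see also \cite{GTV}. These instabilities are compatible with uniqueness. Non-unique solutions of some other semilinear dispersive equations have been constructed in \cite{Christ,Peng,QZ}, in classes where the nonlinear term must be given a generalized meaning.

We use the ordinary notion of solution. For $s\ge1/3$ we have $H^s\subset L^6$, so the following definition makes sense.

\begin{definition}[Solution]\label{def:solution}
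Let $s\geq1/3$. A function $u\in C([0,T];H^s)$ is a solution of \eqref{eq:main} if, in $L^2(\R)$,
\[
 u(t)=e^{-it|D|_\alpha}u_0-i\int_0^te^{-i(t-t')|D|_\alpha}(|u|^2u)(t')\dd t',
 \qquad 0\le t\le T .
\]
\end{definition}

Our main result is that uniqueness fails immediately below the energy space.

\begin{theorem}[Non-uniqueness]\label{thm:main}
Let $\alpha\in\R\cup\{\infty\}$, $1/3\le s<1/2$, $T>0$ and $\varepsilon>0$. There is an odd function $u_0\in H^s(\R)\cap C^\infty(\R)$ with $\norm{u_0}_{H^s}<\varepsilon$ for which \eqref{eq:main} has an uncountable family of solutions in $C([0,T];H^s)$. The family has the following properties.
\begin{enumerate}[\upshape(i)]
\item Each member is the limit in $C([0,T];H^s)$ of smooth finite-energy solutions with data in $C_c^\infty(\R)$.
\item Each member conserves the mass $\norm{u(t)}_2^2$.
\item Two members differ at a sequence of times tending to zero.
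\end{enumerate}
\end{theorem}

\begin{remark}
The Sobolev spaces are nested, so the theorem covers every $s<1/2$. It also covers $L^2\cap L^q$ for every $q<\infty$. Thus the free equation has the uniqueness property in $C([0,T];H^s)$ if and only if $s\ge1/2$. By (i), uniqueness is not restored by keeping only limits of smooth solutions. It is also not restored by any auxiliary space in which such limits would be unique.
\end{remark}

\begin{remark}
Our solutions are odd and therefore do not feel the point interaction. The datum is not compactly supported, and the construction uses the infinite speed of propagation of the equation. The resonance described below needs the defocusing sign. We do not settle the focusing case, nor the question raised in \cite{JW} of uniqueness in the energy space for higher powers.
\end{remark}

We now describe the mechanism. In the frame moving to the right at unit speed, consider a rational bubble $2c\psi^2/(y+i|\psi|^2)$, of height $2c$ and width $|\psi|^2$. If it sits on a smooth background whose local value is $b(t)$, then to leading order $\psi\in\C$ solves the real-linear equation
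\begin{equation}\label{eq:M}
 \dot\psi=\mathsf M_b\psi,\qquad
 \mathsf M_b\psi:=-i\Bigl(\frac{c^2}2+|b|^2\Bigr)\psi+c\,b\,\overline\psi .
\end{equation}
A left-moving pulse with time frequency $c^2$, which we call a \emph{pump}, makes this equation hyperbolic with rate $c|b|$. For large $c$, a pump can produce an enormous gain in a short time and still be small in $H^s$. It is not small in $H^{1/2}$, and this is where the threshold comes from.

We place bubbles with parameters $c_1\ll c_2\ll\cdots$ at points $x_1\ll x_2\ll\cdots$. Each has its own pump, and each starts on the stable direction of \eqref{eq:M}. In one solution all bubbles remain extremely narrow. In the other solutions each bubble is widened, and its far field pushes the preceding bubble off the stable direction. A second weak pulse, the \emph{probe}, gives this far field a component at the frequency to which the preceding bubble responds. Table~\ref{tab:stage} shows one stage. The durations $\tau_n$ are summable, so a signal can come in from $n=\infty$ at time zero.

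\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|l|}
\hline
\textbf{Time interval} & \textbf{Event}\\ \hline
$[2\tau_{n+1},3\tau_{n+1}]$ & A pump widens bubble $n+1$\\
$[\tau_n,2\tau_n]$ & A probe meets bubble $n+1$, whose far field displaces bubble $n$\\
$[2\tau_n,3\tau_n]$ & A pump amplifies the displacement and widens bubble $n$\\ \hline
\end{tabular}\vspace{0.2cm}
\caption{One stage of the cascade.}\label{tab:stage}
\end{table}

Several ingredients have precedents. The bubbles are the Szeg\H{o} solitons of Pocovnicu \cite{Po11}. Their exponential concentration was found by Xu \cite{Xu} for a linearly perturbed Szeg\H{o} equation; see also Thirouin \cite{Th}. The closest work is that of Chen \cite{ChenT}, who realized Xu's trajectories in the periodic half-wave equation and obtained growth of high Sobolev norms; see \cite{ChenR} for cascades on the line. The paper \cite{ChenT} splits the positive frequencies by the square of a Blaschke product and observes that the transverse coordinate only rotates. We use the same splitting in Section~\ref{sec:bubble}. Non-uniqueness through a cascade from infinite frequency was obtained for the Navier--Stokes equations, by different means, by Coiculescu and Palasek \cite{CoPa} and by Cheskidov, Dai and Palasek \cite{CDP}.

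There are two main difficulties. First, a bubble rotates about $c^2$ times per unit time, while the useful instability has only the rate $c^{2\delta}$, with $\delta$ small. A direct Gronwall estimate would destroy the signal, so we need a stability estimate whose losses are polynomial in $c$. Second, a bubble that has delivered its signal does not disappear, and infinitely many such bubbles must be controlled at once. We do this by separating them by distances larger than every power of $c$. The exponential gain of the pumps pays for the weakness of the resulting coupling.

Section~\ref{sec:prelim} collects some general estimates. Section~\ref{sec:bubble} treats one bubble on a smooth background. The initial data are constructed in Section~\ref{sec:data}, the passage of the signal between levels is computed in Section~\ref{sec:cascade}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

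\section{Preliminaries}\label{sec:prelim}

Odd solutions of \eqref{eq:main} do not depend on $\alpha$. From now on we therefore work with
\begin{equation}\label{eq:free}
 i\partial_tu=|D|u+F(u),\qquad F(u):=|u|^2u .
\end{equation}
The linearization of $F$ at $U$ is $\mathcal L_Uh:=2|U|^2h+U^2\overline h$. We write $D=-i\partial_x$, and $P$, $Q$ for the projections onto positive and negative frequencies.

Let $\A$ be the Wiener algebra of functions $\int e^{ix\xi}\dd\nu(\xi)$, normed by the total variation of $\nu$. This norm is invariant under translations, dilations, conjugation and $e^{-it|D|}$. The maps $P$ and $Q$ are contractions of $\A\cap L^2$ in this norm, and
\[
 \norm f_\infty\le\norm f_\A\lesssim\norm f_{H^{3/4}},\qquad
 \Bigl\lVert\frac{\lambda}{x-a\pm i\lambda}\Bigr\rVert_\A=1\quad(a\in\R,\ \lambda>0).
\]

Data in $C_c^\infty(\R)$ generate unique global solutions of \eqref{eq:free} in $\bigcap_kC(\R;H^k)$. They conserve mass and depend continuously on the data \cite{GG12,KLR,Po13}. We call them \emph{smooth solutions}. Odd data give odd solutions. By Duhamel's formula, $\norm{u(t)}_\A\le2\norm{u(0)}_\A$ as long as $t\norm{u(0)}_\A^2\le1/8$. For $|x|>t\ge0$, the convolution kernel of $e^{-it|D|}$ is
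\begin{equation}\label{eq:kernel}
 \mathcal K_t(x)=\frac{it}{\pi(x^2-t^2)} .
\end{equation}

\begin{lemma}\label{lem:weight}
If $u$ is a smooth solution and $\omega$ is real and Lipschitz, then
\[
 \norm{\omega u(t)}_2\le\norm{\omega u(0)}_2+Ct\norm{\omega'}_\infty\norm{u(0)}_2,\qquad t\ge0 .
\]
\end{lemma}

\begin{proof}
By truncation we may assume that $\omega$ is bounded. Then
$i\partial_t(\omega u)=(|D|+|u|^2)\omega u+[\omega,|D|]u$.
Calder\'on's theorem \cite{Cal} bounds the commutator on $L^2$ by $C\norm{\omega'}_\infty$.
\end{proof}

The next lemma controls the empty regions between the bubbles. For $\ell\ge10^6$ put
\[
 \Z_\ell=\{\ell/200\le|x|\le9\ell/10\},\qquad \Z'_\ell=\{\ell/40\le|x|\le3\ell/5\}.
\]

\begin{lemma}\label{lem:zone}
Let $T\le1$ and let $u$ be a smooth solution with
\begin{equation}\label{eq:zonehyp}
 \norm{u(0)}_2\le1,\qquad u(0)=0\ \text{on }\Z_\ell,\qquad
 \int_0^T\norm{u(t)}_{L^\infty(\Z_\ell)}^2\dd t\le1 .
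\end{equation}
Let $\theta$ be smooth, with $\theta'$ supported in $\{1/80\le|x|\le7/10\}$, and set $\theta_\ell=\theta(\cdot/\ell)$. Then, on $[0,T]$,
\[
 \norm{[\theta_\ell,|D|]u}_{H^2}\le C_\theta\,\ell^{-1},\qquad
 \norm u_{H^2(\Z'_\ell)}\lesssim\ell^{-1}.
\]
\end{lemma}

\begin{proof}
Choose a real $\varkappa\in C_c^\infty(0,1)$ with $\int\varkappa^2=1$, and let $H(x)=\int_{-\infty}^x\varkappa^2$. Then $i[|D|,H]=\varkappa\sgn(D)\varkappa+R$, where $R$ has the kernel
\[
 \frac{i}{\pi(x-x')}\Bigl(\frac{H(x)-H(x')}{x-x'}-\varkappa(x)\varkappa(x')\Bigr).
\]
This kernel is smooth, and it is $O(\langle x-x'\rangle^{-2})$ together with all its derivatives.

For a component $[a,b]$ of $\Z_\ell$, let $\eta=H(x-a-t)-H(x-b+1+t)$. The negative term $\partial_t\eta$ dominates the two terms of the form $\varkappa\sgn(D)\varkappa$. The terms containing $R$ are bounded by $C\norm u_2^2$ after integration by parts. Hence
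\[
 \frac{\dd}{\dd t}\int\eta|\partial_x^ju|^2\le C+2\int\eta\,|\partial_x^ju|\,|\partial_x^jF(u)|,\qquad j=1,2 .
\]
For $j=1$, Gronwall's lemma gives $\norm u_{H^1(a+2,b-2)}\lesssim1$. For $j=2$, repeat the argument on $[a+2,b-2]$. Here we use $|\partial_x^2F(u)|\lesssim|u_{xx}|+|u_x|^2$ and
\[
 \int\eta|u_x|^4\lesssim\norm{\eta|u_x|^2}_\infty\lesssim1+\int\eta|u_{xx}|^2 .
\]
We obtain $\norm u_{H^2(a+4,b-4)}\lesssim1$.

Let $\tilde\theta$ be smooth, equal to $1$ on $\{1/100\le|x|\le3/4\}$ and supported in $\{1/150\le|x|\le4/5\}$. Then $\norm{\tilde\theta_\ell u}_{H^2}\lesssim1$. On the Fourier side, the norm of $[\theta_\ell,|D|]$ on $H^2$ is at most $C\int\langle\xi\rangle^2|\widehat{\theta_\ell'}|\dd\xi\lesssim\ell^{-1}$. The operator $[\theta_\ell,|D|](1-\tilde\theta_\ell)$ has the kernel
\[
 \frac{\theta_\ell(x')-\theta_\ell(x)}{\pi(x-x')^2}\,\bigl(1-\tilde\theta_\ell(x')\bigr),
\]
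which vanishes for $|x-x'|<\ell/400$. By Schur's test it maps $L^2$ to $H^2$ with norm $O(\ell^{-1})$. This proves the first estimate.

For the second, take $\theta$ supported in $\{1/80\le|x|\le7/10\}$ with $\theta_\ell=1$ on $\Z'_\ell$. We have $\norm{|u|^2\theta_\ell u}_{H^2}\lesssim\norm{\theta_\ell u}_{H^2}$. Now apply Gronwall's lemma in $H^2$ to the equation for $\theta_\ell u$, whose initial value is zero.
\end{proof}

\begin{lemma}\label{lem:ode}
Let $\Gamma$ be nondecreasing. Suppose that the propagator of a real-linear equation $\dot\psi=\mathsf A(t)\psi$ satisfies $\norm{\Phi(t,t')}\le C_1e^{|\Gamma(t)-\Gamma(t')|}$. If $\epsilon=\int\norm{E(t)}\dd t\le1$, then the propagator of $\dot\psi=(\mathsf A+E)\psi$ satisfies
\[
 \norm{\Phi_E(t,t')-\Phi(t,t')}\le C(C_1)\,\epsilon\,e^{|\Gamma(t)-\Gamma(t')|}.
\]
\end{lemma}

\begin{proof}
Since $\Gamma$ is monotone, the exponents in Duhamel's formula add up. Divide by $e^{|\Gamma(t)-\Gamma(t')|}$ and apply Gronwall's lemma.
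\end{proof}

\section{A bubble on a smooth background}\label{sec:bubble}

In this section we justify \eqref{eq:M} with errors that are polynomial in $c$. We work in the frame moving to the right at unit speed, with space variable $y$. In this frame $|D|$ is replaced by $L:=|D|-D=2|D|Q$.

We shall use the weak norm $\norm h_-:=\norm{\langle D/c^2\rangle^{-1}h}_2$. It satisfies
\begin{equation}\label{eq:minus}
\begin{gathered}
 \norm{\delta_y}_-\lesssim c,\qquad \norm{\delta_y-\delta_0}_-\lesssim c^2|y|^{1/2},\\
 \norm{mh}_-\lesssim(\norm m_\infty+c^{-2}\norm{m'}_\infty)\norm h_-,\qquad
 \Bigl|\int mh\Bigr|\lesssim(\norm m_2+c^{-2}\norm{m'}_2)\norm h_- .
\end{gathered}
\end{equation}
We also set
\[
 J(\psi,b):=-4\pi ic^3\psi^2+8\pi c^2b|\psi|^2 .
\]

\begin{proposition}\label{prop:bubble}
There is an absolute constant $N\ge3$ such that the following holds for all large $c$. Let $T\le1$, and let $U,w\in C([0,T];H^2)\cap C^1([0,T];H^1)$ satisfy
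\begin{equation}\label{eq:Uhyp}
 \norm U_\A+\norm U_2\le1,\qquad \norm{\partial_yU}_\A+\norm{\partial_tU}_\infty\le c^2,
\end{equation}
\[
 i\partial_tw=Lw+F(U+w)-F(U),\qquad
 w(0)=\frac{2c\psi_0^2}{y+i|\psi_0|^2},\qquad0<|\psi_0|<c^{-2N}.
\]
Then there are $C^1$ functions $\psi\neq0$, $\tilde c$ and $y_0$, starting from $\psi_0$, $c$ and $0$, defined until time $T$ or until $|\psi|$ reaches $c^{-2N}$. They depend continuously on $(U,w)$. With
\[
 \phi=\frac{2\tilde c\,\psi^2}{y-y_0+i|\psi|^2},\qquad b(t)=U(t,0),\qquad W(t)=\max_{[0,t]}|\psi|^2,
\]
and $\mathcal N=F(U+w)-F(U)-\mathcal L_Uw$, we have
\begin{gather}
 \norm{w-\phi}_\A+|\tilde c-c|+\frac{|\dot\psi-\mathsf M_b\psi|}{|\psi|}\le c^NW^{9/16},
 \qquad|y_0|\le c^NW,\label{eq:b1}\\
 \norm w_-\le c^NW,\qquad\norm w_2\le c^NW^{1/2},\qquad\norm w_{H^{1/2}}\le c^N,\label{eq:b2}\\
 \Bigl|\int\mathcal N\dd y-J(\psi,b)\Bigr|+\norm{\mathcal N-J(\psi,b)\delta_0}_-\le c^NW^{17/16}.\label{eq:b3}
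\end{gather}
\end{proposition}

\begin{proof}
In this proof, exponents denoted by $C$ do not depend on $N$, and $N$ is chosen larger than all of them. Put
\[
 \lambda=|\psi|^2,\quad r=2\tilde c\psi^2,\quad p=y_0-i\lambda,\quad
 \phi=\frac r{y-p},\quad B=\frac{y-\bar p}{y-p}.
\]
We look for a decomposition
\[
 w=\phi+\rho,\qquad\rho=B^2g+k,\qquad g=Pg,\qquad k=Qw .
\]
Equivalently, the holomorphic extension of $Pw-\phi$ must have a double zero at $\bar p$. At $t=0$ this holds with $g=k=0$. We argue by continuity, under the assumptions
\begin{equation}\label{eq:boot}
 \varrho:=\norm g_\A+\norm k_\A\le c^{-2},\quad|\tilde c-c|\le1,\quad|y_0|\le c^3W,\quad W\le c^{-4N}.
\end{equation}
Step 3 shows that the two conditions at $\bar p$ are then nondegenerate in $(r,p)$. The implicit function theorem therefore continues the decomposition, with continuous dependence, as long as \eqref{eq:boot} holds.

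\smallskip\noindent\emph{Step 1: Freezing the background.}
Let $f=b+\phi$ and $\mathcal S=F(U+w)-F(U)$. We have
\[
 \bigl(U-U(y_0)\bigr)\phi=r\,\frac{y-y_0}{y-p}\int_0^1\partial_yU\bigl(y_0+\theta(y-y_0)\bigr)\dd\theta,
\]
and there is a similar formula for $\bar\phi$. Hence
\begin{equation}\label{eq:freeze}
 \norm{(U-b)\phi}_\A+\norm{(U-b)\bar\phi}_\A\lesssim c^3(\lambda+|y_0|)\lesssim c^6W .
\end{equation}
Expanding the cubic polynomial and using $c\varrho\le1$, we find
\begin{equation}\label{eq:S}
 \mathcal S=F(f)-F(b)+\mathcal L_f\rho+\mathcal R,\qquad\norm{\mathcal R}_\A\lesssim\varrho+c^CW .
\end{equation}
For the same reasons, $u:=U+w$ satisfies $\norm{u^2-f^2}_\infty\lesssim1$.

\smallskip\noindent\emph{Step 2: The negative frequencies.}
Pointwise, $|\mathcal S|\lesssim|w|+c^2|\phi|$ and $|\mathcal N|\lesssim c|w|^2$. Also $\norm\phi_2\lesssim c\lambda^{1/2}$ and $\norm{w(0)}_-\lesssim c^2W$. Gronwall's lemma and \eqref{eq:minus} give
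\[
 \norm w_2+\norm{\mathcal S}_2\lesssim c^3W^{1/2},\qquad\norm w_-\lesssim c^CW .
\]
Let dots denote time derivatives. Then $i\partial_t\dot k=L\dot k+Q\dot{\mathcal S}$, where
\[
 \dot{\mathcal S}=\mathcal L_u\dot k+\mathcal L_u(-iP\mathcal S)+(\mathcal L_u-\mathcal L_U)\dot U .
\]
The last two terms are $O(c^CW^{1/2})$ in $L^2$. In the energy estimate for $\dot k$, the real potential $2|u|^2$ drops out, and what remains of the first term is $\Im\int u^2\bar{\dot k}^2$. The function $f\bar{\dot k}$ has only positive frequencies, so $\int f^2\bar{\dot k}^2=0$. Since $u^2-f^2$ is bounded,
\[
 \frac{\dd}{\dd t}\norm{\dot k}_2\lesssim\norm{\dot k}_2+c^CW^{1/2},\qquad\dot k(0)=-iQ\mathcal S(0).
\]
As $Lk=i\dot k-Q\mathcal S$, we conclude that $\norm k_{H^1}\lesssim c^CW^{1/2}$. By interpolation,
\begin{equation}\label{eq:k}
 \norm k_\A\lesssim\norm k_{H^{-1}}^{1/8}\norm k_{H^1}^{7/8}\lesssim c^CW^{9/16}.
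\end{equation}

\smallskip\noindent\emph{Step 3: The parameters.}
The function $P(F(f)-F(b))$ is the principal part at $p$ of a rational function:
\[
 P\bigl(F(f)-F(b)\bigr)=\frac{(\tilde c^2+2|b|^2)r+4i\lambda\tilde c^2b}{y-p}
 +\frac{r(r\bar b+2i\lambda\tilde c^2)}{(y-p)^2}.
\]
Define $\pi_1$ and $\pi_2$ by
\begin{equation}\label{eq:mod}
 i\dot p=r\bar b+2i\lambda\tilde c^2+\lambda\pi_1,\qquad
 i\dot r=(\tilde c^2+2|b|^2)r+4i\lambda\tilde c^2b+\lambda\pi_2 .
\end{equation}
The equation $i\partial_tPw=P\mathcal S$ becomes
\begin{equation}\label{eq:Pw}
 \frac{\lambda\pi_2}{y-p}+\frac{r\lambda\pi_1}{(y-p)^2}+iB^2\dot g+2iB\dot Bg=P(\mathcal L_f\rho+\mathcal R).
\end{equation}
At $y=\bar p$, evaluate this identity and $\lambda$ times its derivative. The first two terms give
\[
 \frac{\pi_2}{2i}-\frac{r\pi_1}{4\lambda}\qquad\text{and}\qquad\frac{\pi_2}4+\frac{r\pi_1}{4i\lambda}.
\]
As a linear map of $(\pi_2,r\pi_1/\lambda)$, this pair has determinant $-1/16$. The third term gives zero, and the fourth gives $O((c^2+|\pi_1|)\norm g_\A)$. For $h=Ph$ we have $|h(\bar p)|+\lambda|h'(\bar p)|\le2\norm h_\A$. This proves the nondegeneracy, together with
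\begin{equation}\label{eq:pi}
 |\pi_2|+c|\pi_1|\lesssim c^2\varrho+c^CW .
\end{equation}

\smallskip\noindent\emph{Step 4: The transverse part.}
On the real line, \eqref{eq:mod} gives
\[
 i\bar B\dot B=2\Re\frac{i\dot p}{y-p}=|f|^2-|b|^2+2\Re\frac{\lambda\pi_1}{y-p}.
\]
Apply $P\bar B^2$ to \eqref{eq:Pw}. This annihilates the first two terms. Since $\bar Bf$ is bounded and holomorphic in the lower half-plane, we also have $P\bigl((\bar Bf)^2\bar B^2\bar g\bigr)=0$. Hence $P\bar B^2\mathcal L_f(B^2g)=2P(|f|^2g)$. The large potential $|f|^2$ cancels, and we are left with
\[
 i\dot g=2|b|^2g-4P\Bigl(g\Re\frac{\lambda\pi_1}{y-p}\Bigr)+P\bar B^2(\mathcal L_fk+\mathcal R).
\]
By \eqref{eq:S}, \eqref{eq:k} and \eqref{eq:pi}, the right side has norm $O(\norm g_\A+c^CW^{9/16})$ in $\A$. It follows that
\[
 \varrho+|\pi_1|+|\pi_2|\lesssim c^CW^{9/16}.
\]
If $\pi_1=\pi_2=0$, then \eqref{eq:mod} preserves $\tilde c=|r|/(2\lambda)$, and for $\psi^2=\lambda r/|r|$ it reduces to \eqref{eq:M} with $\tilde c$ in place of $c$. In general, the errors in $\dot{\tilde c}$ and $\dot\psi/\psi$ are $O(|\pi_2|+c|\pi_1|)$. Moreover $|\dot y_0|\lesssim c^2\lambda$. This proves \eqref{eq:b1} and improves the first three bounds in \eqref{eq:boot}.

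\smallskip\noindent\emph{Step 5: The remaining estimates.}
Let $\mathcal V(U,w)=\frac12|U+w|^4-\frac12|U|^4-2\Re(\overline{F(U)}w)$. Then
\[
 \frac{\dd}{\dd t}\langle w,Dw\rangle=2\Re\int\overline{w_y}\,\mathcal S
 =-\int\mathrm d_U\mathcal V\cdot U_y=O\bigl(c^3\norm w_2^2\bigr).
\]
Initially $\langle w,Dw\rangle=2\pi c^2$. Since $\norm w_{\dot H^{1/2}}^2=\langle w,Dw\rangle+2\norm k_{\dot H^{1/2}}^2$, this completes the proof of \eqref{eq:b2}.

Finally, $\mathcal N=2U|w|^2+\bar Uw^2+|w|^2w$. Let $\mathcal N_0=2b|\phi|^2+\bar b\phi^2+|\phi|^2\phi$. We have $|U-b|\lesssim c|y|^{1/2}$ and $\int|y|^{1/2}|\phi|^2\lesssim c^CW^{3/2}$. Therefore
\[
 \norm{\mathcal N-\mathcal N_0}_1\lesssim c^CW^{3/2}+\norm\rho_\infty(\norm\phi_2+\norm\rho_2)\lesssim c^CW^{17/16}.
\]
By residues, $\int\mathcal N_0=-4\pi i\tilde c^3\psi^2+8\pi\tilde c^2b|\psi|^2$. Now \eqref{eq:b3} follows from \eqref{eq:b1} and \eqref{eq:minus}.
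\end{proof}

\section{Construction of the initial data}\label{sec:data}

In this section we fix the scales and define the pumps and probes. We then choose, level by level, the initial phase of each bubble and the sign of each probe.

\subsection{Scales and backgrounds}

Fix $s<s'<1/2$, and set $\delta=\min\{1/10,(1-2s')/3\}$. Choose $K$ with $K\ge8(N+40)$ and $K(1-2s')\ge N+2$. The large number $c_0$ is chosen last. Define
\[
 c_{n+1}=c_n^{10/\delta},\quad\tau_n=c_n^{-\delta},\quad\ell_n=\exp(c_n^\delta),\quad
 x_{n+1}=\ell_n,\quad\beta_n=c_n^{-10},\quad\mathcal G_n=c_{n+1}^{2K+12}.
\]
From now on, implicit constants may depend on $s$ and $s'$, but not on $n$, on $c_0$, or on the parameters $M$ and $\mu$ introduced below. The symbol $O(c_n^{-\infty})$ denotes a quantity that is $O_A(c_n^{-A})$ for every $A$. Since $c_{n\pm1}$ are fixed powers of $c_n$, the index may be shifted in this symbol. In particular $1/x_n=O(c_n^{-\infty})$.

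For $n\geq1$ let
\[
 \mathsf p_n(x)=\frac1{(x-\ell_n)^2}-\frac1{(x+\ell_n)^2}=\frac{4\ell_nx}{(\ell_n^2-x^2)^2},
 \qquad\sigma_n=\mathsf p_n(x_n)\asymp x_n\ell_n^{-3},
\]
and define $\gamma_n$ by
\begin{equation}\label{eq:gamma}
 \ell_n^{-5}\,e^{\gamma_n\tau_n}\,\sigma_n=\mathcal G_n .
\end{equation}
Then $\ell_n^7\le e^{\gamma_n\tau_n}\le\ell_n^9$, so $\gamma_n\asymp c_n^{2\delta}$.

When level $n$ is under discussion, we regard functions of $(t,x)$ as functions of $(t,y)$, with $y=x-x_n-t$. We then take $c=c_n$ in $\mathsf M_b$, $J$ and $\norm\cdot_-$, and we often drop the index $n$.

Fix $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$. The pump and the probe of level $n$ are the two terms of
\[
 \mathcal P_n(y)=\frac{\gamma_n}{c_n}\,\varphi\Bigl(\frac y{2\tau_n}-2\Bigr)e^{-ic_n^2y/2}
 +\epsilon_n\,i\beta_n\,\varphi\Bigl(\frac y{2\tau_{n-1}}-1\Bigr)e^{-ic_{n-1}^2y/2}.
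\]
The sign $\epsilon_n=\pm1$ is chosen below. The two terms have disjoint supports in $(0,1)$. Put
\[
 U_n^0(t,y)=\mathcal P_n(y+2t)\,e^{-it|\mathcal P_n(y+2t)|^2},\qquad b_n^0(t)=U^0_n(t,0).
\]
For $0\le t\le1$ we have
\begin{equation}\label{eq:U0}
 \norm{U^0}_{\A\cap L^2}\lesssim c^{-1+2\delta},\qquad
 \norm{\partial_yU^0}_{\A\cap L^2}\lesssim c^{1+2\delta},\qquad
 \norm{U^0}_{H^{s'}}\lesssim c^{-\delta}.
\end{equation}
Each pulse contains at least a fixed positive power of $c$ oscillations. Repeated integration by parts therefore gives
\begin{equation}\label{eq:osc}
 \norm{PU^0}_{H^3}+\Bigl|\int U^0\Bigr|+\Bigl|\int F(U^0)\Bigr|=O(c^{-\infty}).
\end{equation}
Since $i\partial_tU^0-LU^0-F(U^0)=-2DPU^0$, the function $U^0$ solves \eqref{eq:free} up to $O(c^{-\infty})$ in $H^2$.

Let
\[
 \Gamma_n(t)=\gamma_n\int_0^t\varphi(t'/\tau_n-2)\dd t'.
\]
This function vanishes for $t\le2\tau_n$ and equals $\gamma_n\tau_n$ for $t\ge3\tau_n$. Define $t_n\in(2\tau_n,3\tau_n)$ by $e^{2\Gamma_n(t_n)}=\ell_n^3$.

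In the variable $X=e^{ic^2t/2}\psi$, the equation $\dot\psi=\mathsf M_{b^0}\psi$ reads $\dot X=\dot\Gamma\,\overline X+O(c^{-1})X$. By Lemma~\ref{lem:ode}, its propagator is $O(e^{|\Gamma(t)-\Gamma(t')|})$. Its solution $\Psi_n$ with $\Psi_n(0)=e^{-\gamma_n\tau_n}$ satisfies
\begin{equation}\label{eq:Psi}
 \Psi_n(t)=e^{-ic^2t/2}\,e^{\Gamma(t)-\gamma\tau}\bigl(1+O(c^{-1})\bigr),\qquad0\le t\le1 .
\end{equation}

Fix an even smooth function $\vartheta$, nonincreasing on $[0,\infty)$, equal to $1$ on $[-1/4,1/4]$ and supported in $[-1/2,1/2]$. Set
\[
 \vartheta_n=\vartheta(x/\ell_n),\quad\tilde\vartheta_n=\vartheta(4x/\ell_n),\quad
 \vartheta_n^\flat=\vartheta(8x/\ell_n),\quad\chi_n=(\vartheta_n-\vartheta_{n-1})\mathbf 1_{x>0}.
\]
If $u$ is a smooth solution, then $\chi_nu$ solves
\begin{equation}\label{eq:forced}
 i\partial_tU=|D|U+F(U)+\mathcal F_n,\qquad
 \mathcal F_n:=[\chi_n,|D|]u+(\chi_n-\chi_n^3)F(u).
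\end{equation}

\begin{lemma}\label{lem:background}
Let $T\leq1$, and let $u$ satisfy \eqref{eq:zonehyp} for $\ell=\ell_{n-1}$ and for $\ell=\ell_n$. Let $U$ solve \eqref{eq:forced} with $U(0)=\mathcal P_n+O(c^{-\infty})$ in $H^2$. Then $U$ exists on $[0,T]$, satisfies \eqref{eq:Uhyp}, and $U=U_n^0+O(c^{-\infty})$ in $H^2$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:zone} gives $\norm{\mathcal F_n}_{H^2}\lesssim\ell_{n-1}^{-1}$. As $\norm{U^0}_\A$ is small, Gronwall's lemma in $\A$ gives $\norm{U-U^0}_\A=O(c^{-\infty})$. The bound in $H^2$ then follows from
\[
 \norm{F(U)-F(U^0)}_{H^2}\lesssim\norm{U-U^0}_{H^2}+\norm{U^0}_{H^2}\norm{U-U^0}_\infty .
\]
Finally, \eqref{eq:Uhyp} follows from \eqref{eq:U0} and the equation.
\end{proof}

\subsection{The signal emitted by a bubble}

By \eqref{eq:kernel}, the far field of a source is governed by its integral in space, integrated twice in time. We compute this quantity for a widened bubble in the linear approximation. Let $\mathsf w_n\in C([0,1];H^{-1})$ solve
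\begin{equation}\label{eq:wmodel}
 i\partial_t\mathsf w=L\mathsf w+\mathcal L_{U^0}\mathsf w+J(\Psi,b^0)\delta_0,\qquad\mathsf w(0)=0,
\end{equation}
and put
\[
 \Sigma_n^0(t)=-i\int_0^t(t-t')\Bigl(J(\Psi,b^0)+\int\mathcal L_{U^0}\mathsf w\dd y\Bigr)\dd t'.
\]
By \eqref{eq:minus} and \eqref{eq:U0},
\begin{equation}\label{eq:Lfun}
 \norm{\mathcal L_{U^0}h}_-\lesssim\norm h_-,\qquad
 \Bigl|\int\mathcal L_{U^0}h\Bigr|\lesssim c^{-2+4\delta}\norm h_- .
\end{equation}
In particular $|\Sigma_n^0|\lesssim c_n^3$. We do not need to know $\Sigma_n^0$ itself, but only how it depends on the sign of the probe. Let $\Delta$ denote the value for $\epsilon_n=1$ minus the value for $\epsilon_n=-1$.

\begin{lemma}\label{lem:probe}
Let $d=c_{n-1}$. Then, on $[0,1]$,
\[
 \Delta\Sigma_n^0(t)=16\pi\beta_nd^{-2}\,\varphi(t/\tau_{n-1}-1)\,e^{-id^2t}+O(\beta_nd^{-3}).
\]
\end{lemma}

\begin{proof}
The pump and the probe have disjoint supports, so $\mathcal L_{U^0}$ does not depend on $\epsilon_n$. Let $r=2c\Psi^2$ and $b=b^0$. By \eqref{eq:M},
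\[
 \dot r=-i(c^2+2|b|^2)r+4c^2b|\Psi|^2,\qquad J(\Psi,b)=2\pi\dot r+4\pi i|b|^2r .
\]
The two signs give the same $r$ for $t\le\tau_{n-1}$. For later times,
\[
 b=\epsilon_n\mathsf b+O(\beta^3),\qquad \mathsf b(t):=i\beta\varphi(t/\tau_{n-1}-1)e^{-id^2t},
\]
and $|\Psi|^2=m+O(c\beta)$, where $m=|\Psi(\tau_{n-1})|^2=1+O(c^{-1})$. Consequently
\[
 \partial_t\Delta r=-ic^2\Delta r+8c^2m\,\mathsf b+O(c^3\beta^2).
\]
Integrate by parts twice in Duhamel's formula, and recall that $\beta=c^{-10}$. This gives
\[
 \Delta r=-8im\,\mathsf b+O(\beta d^4c^{-2}),\qquad\partial_t\Delta r=O(\beta d^4).
\]
Thus $\Delta J=2\pi\partial_t\Delta r+O(c\beta^2)=O(\beta d^4)$, and $\norm{\Delta\mathsf w}_-\lesssim c\beta d^4$. By \eqref{eq:Lfun} and $c\ge d^{100}$, the contribution of $\Delta\mathsf w$ to $\Delta\Sigma^0$ is $O(\beta d^{-3})$. Hence
\[
 \Delta\Sigma^0=-2\pi i\int_0^t\Delta r+O(\beta d^{-3})=-16\pi\int_0^t\mathsf b+O(\beta d^{-3}).
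\]
Finally, $\int_0^t\mathsf b=id^{-2}\mathsf b(t)+O(\beta d^{-4}\tau_{n-1}^{-1})$.
\end{proof}

\subsection{The choice of phases and signs}

Let $\kappa\in C_c^\infty(-1,1)$ equal $1$ near the origin, and write $\OO h(x)=h(x)-h(-x)$. Given $\psi_n^{\rm in}\in\C$ with $|\psi_n^{\rm in}|\asymp\ell_n^{-5}$, the $n$-th \emph{cluster} is
\[
 \mathcal C_n=\mathcal P_n(y)+\kappa(y)\,\frac{2c_n(\psi_n^{\rm in})^2}{y+i|\psi_n^{\rm in}|^2},\qquad y=x-x_n .
\]
It belongs to $C_c^\infty(x_n-1,x_n+1)$ and satisfies
\begin{equation}\label{eq:cluster}
 \norm{\mathcal C_n}_{H^{s'}}\lesssim c_n^{-\delta},\qquad\norm{\mathcal C_n}_\A\lesssim c_n,\qquad
 \int\mathcal C_n=O(c_n^{-\infty}).
\end{equation}

Set $\epsilon_1=1$. Suppose that $\mathcal C_1,\dots,\mathcal C_{n-1}$ and $\epsilon_n$ have been chosen. We now choose $\psi_n^{\rm in}$ and $\epsilon_{n+1}$.

Let $V=V_n$ be the smooth solution with datum $\sum_{m<n}\OO\mathcal C_m+\OO\mathcal P_n$. Since $c_{n-1}^2\tau_n=c_{n-1}^{-8}$, on $[0,3\tau_n]$ we have
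\begin{equation}\label{eq:V}
 \norm V_\A\lesssim c_{n-1},\qquad\norm{xV}_\A\lesssim x_nc_{n-1}.
\end{equation}
The second bound follows from the equation for $xV$, because $[x,|D|]=i\sgn(D)$ and $V(0)$ is supported in $|x|\le2x_n$. Thus $V$ satisfies \eqref{eq:zonehyp} on $[0,3\tau_n]$ for every $\ell_m$. Lemma~\ref{lem:background}, applied to $\chi_nV$, gives
\[
 b^{\rm r}(t):=V(t,x_n+t)=b_n^0(t)+O(c^{-\infty}).
\]

The equation $\dot\psi=\mathsf M_{b^{\rm r}}\psi$ preserves the bracket $\{\psi_1,\psi_2\}=\Im(\overline{\psi_1}\psi_2)$. Apply Lemma~\ref{lem:ode} forward from $0$ and backward from $3\tau_n$. We obtain solutions $\psi^{\rm u}$ and $\psi^{\rm s}$ on $[0,3\tau_n]$ with $\psi^{\rm u}(0)=1$, $\{\psi^{\rm u},\psi^{\rm s}\}=1$ and
\begin{equation}\label{eq:us}
 \psi^{\rm u}=e^{\gamma\tau}\Psi\,\bigl(1+O(c^{-\infty})\bigr),\qquad
 \psi^{\rm s}=ie^{-ic^2t/2-\Gamma(t)}\bigl(1+O(c^{-1})\bigr).
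\end{equation}
We put the bubble on the stable direction:
\[
 \psi_n^{\rm in}:=\ell_n^{-5}\psi^{\rm s}(0).
\]

Next we describe the linear response of this bubble to a signal $\Sigma\in C([0,t_n];\C)$. Let
\[
 Z_\Sigma(t,x)=\frac i{\pi\sigma_n}\,\Sigma(t)\,\tilde\vartheta_n(x)\,\mathsf p_n(x),
\]
and let $Y_\Sigma$ solve
\begin{equation}\label{eq:Y}
 i\partial_tY=|D|Y+\vartheta_n^\flat\,\mathcal L_V(Z_\Sigma+Y),\qquad Y(0)=0 .
\end{equation}
The function $\tilde\vartheta_n\mathsf p_n/\sigma_n$ is $x/x_n$ times a function that is bounded in $\A$. By \eqref{eq:V}, we get $\norm{Y_\Sigma}_\A\lesssim c_{n-1}^{-8}\norm\Sigma_\infty$. Hence
\[
 z_\Sigma(t):=(Z_\Sigma+Y_\Sigma)(t,x_n+t)=\frac i\pi\Sigma(t)+O\bigl(c_{n-1}^{-8}\norm\Sigma_\infty\bigr).
\]
Define the real-linear functional
\begin{equation}\label{eq:Lambda}
 \Lambda_n(\Sigma)=\int_0^{t_n}\Bigl(c\Im\bigl(\overline{z_\Sigma}\,(\psi^{\rm s})^2\bigr)
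 +2\Re\bigl(\overline{b^{\rm r}}z_\Sigma\bigr)|\psi^{\rm s}|^2\Bigr)\dd t .
\end{equation}
By \eqref{eq:us},
\[
 \Lambda_n(\Sigma)=\frac{c_n}\pi\Re\int_0^{t_n}\overline{\Sigma(t)}\,e^{-ic_n^2t-2\Gamma_n(t)}\dd t
 +O\bigl(c_n\tau_nc_{n-1}^{-8}\norm\Sigma_\infty\bigr).
\]
The functional $\Lambda_n$ does not depend on $\epsilon_{n+1}$, and $\Gamma_n=0$ on $[\tau_n,2\tau_n]$. Lemma~\ref{lem:probe} therefore gives
\[
 \Lambda_n(\Delta\Sigma_{n+1}^0)=\bigl(16+O(c_{n-1}^{-8})\bigr)\beta_{n+1}\tau_n/c_n .
\]
So we can choose $\epsilon_{n+1}$ in such a way that $\nu_n:=\Lambda_n(\Sigma^0_{n+1})$ satisfies
\begin{equation}\label{eq:nu}
 c_{n+1}^{-11}\le|\nu_n|\le c_{n+1}^4 .
\end{equation}
This completes the induction.

The datum of Theorem~\ref{thm:main} is
\[
 u_0=\sum_{n\ge1}\OO\mathcal C_n .
\]
It is smooth and odd, and $\norm{u_0}_{H^{s'}}\lesssim c_1^{-\delta}$. For $M\ge1$ and $0\le\mu\le1$, let $u_0^{M,\mu}$ be the sum of the first $M$ terms, with $\psi_M^{\rm in}$ replaced by
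\[
 \ell_M^{-5}\bigl(\psi^{\rm s}(0)+\mu\,\sigma_M\psi^{\rm u}(0)\bigr).
\]
Let $u^{M,\mu}$ be the corresponding smooth solution. By \eqref{eq:cluster}, $u_0^{M,\mu}\to u_0$ in $H^{s'}$ as $M\to\infty$, uniformly in $\mu$.

\section{Transmission of the signal}\label{sec:cascade}

In this section we show that the final widths of consecutive bubbles obey a quadratic recursion. Fix $M$ and $\mu$, and write $u=u^{M,\mu}$.

Suppose that $|u|\le1$ on $[0,T']\times\bigcup_{n=0}^M\Z_{\ell_n}$, where $T'\le1$. For $1\le n\le M$, let $U_n$ solve \eqref{eq:forced} with datum
\[
 U_n(0)=\chi_nu(0)-\frac{2c_n(\psi^{\rm in}_n)^2}{y+i|\psi^{\rm in}_n|^2}.
\]
This datum is $\mathcal P_n+O(c_n\ell_n^{-10})$ in $H^2$, so Lemma~\ref{lem:background} applies. The functions $\chi_nu$ and $U_n$ solve the same forced equation. Hence Proposition~\ref{prop:bubble} applies to $U_n$ and
\[
 w_n:=\chi_nu-U_n .
\]
It provides $\psi_n$, $\phi_n$, $W_n$ and $b_n$.

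\begin{definition}[Admissible time]
A time $T'\le1$ is admissible if $|u|\le1$ on the set above, and if each $\psi_n$ is defined on $[0,T']$ and satisfies $|\psi_n|\le2c_n^{-K}$ there.
\end{definition}

The main result of this section is the following.

\begin{proposition}\label{prop:transfer}
Let $T'$ be admissible and $1\le n\le M$. If $T'<t_n$, then $\psi_n=O(c_n^{-\infty})$ on $[0,T']$. If $T'\ge t_n$, there is a real number $a_n$ such that
\begin{equation}\label{eq:shape}
 \psi_n(t)=a_n\Psi_n(t)+O\bigl(c_n^{-40}|a_n|+c_n^{-\infty}\bigr),\qquad0\le t\le T'.
\end{equation}
These numbers satisfy $a_M=\mathcal G_M\mu+O(c_M^{-\infty})$ and, for $n<M$,
\begin{equation}\label{eq:rec}
 a_n=\mathcal G_n\bigl(\nu_n+O(c_{n+1}^{-20})\bigr)\,a_{n+1}^2+O(c_{n+1}^{-\infty}).
\end{equation}
\end{proposition}

We first record some uniform bounds and compute the field that acts on a bubble.

\subsection{Uniform bounds and the far field}

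Let $\omega(x)$ be the distance from $|x|$ to $\{x_1,\dots,x_M\}$.

\begin{lemma}\label{lem:uniform}
Let $T'$ be admissible. On $[0,T']$ we have $|u|\le1/2$ on $\bigcup_{n=0}^M\Z_{\ell_n}$, and
\[
 \norm u_{H^{s'}}\lesssim1,\qquad\norm{\vartheta_nu}_\A\lesssim c_n,\qquad\int(1+\omega)|F(u)|\dd x\lesssim1 .
\]
\end{lemma}

\begin{proof}
Since $u$ is odd,
\[
 u=\vartheta_0u+\sum_{n=1}^M\OO(U_n+w_n)+(1-\vartheta_M)u .
\]
The first and last terms solve equations of the form \eqref{eq:forced} with zero data. By Lemma~\ref{lem:zone} and Gronwall's lemma, they are $O(\ell_0^{-1})$ in $H^2$. By \eqref{eq:b2} and the choice of $K$,
\[
 \norm{w_n}_{H^{s'}}\le c_n^NW_n^{(1-2s')/2}\le c_n^{-1}.
\]
The first three assertions now follow from \eqref{eq:b1}, \eqref{eq:U0} and Lemma~\ref{lem:background}. For the last one, bound the integral by $\norm u_4^2\norm{(1+\omega)u}_2$ and use Lemma~\ref{lem:weight}.
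\end{proof}

By \eqref{eq:b1} and Lemma~\ref{lem:background}, on an admissible interval we have
\begin{equation}\label{eq:rough}
 \dot\psi_n=(\mathsf M_{b_n^0}+E)\psi_n,\qquad\norm{E(t)}\le c_n^{-40}.
\end{equation}
Lemma~\ref{lem:ode} gives $|\psi_n|\lesssim\ell_n^{-5}e^{\Gamma_n}$. Hence
\begin{equation}\label{eq:early}
 W_n\lesssim\ell_n^{-7},\qquad W_n^{9/16}\lesssim\ell_n^{-63/16}\qquad\text{for }t\le t_n .
\end{equation}

The signal sent by level $n+1$ is
\begin{equation}\label{eq:Sigma}
 \Sigma_{n+1}(t)=t\int\mathcal C_{n+1}\dd x-i\int_0^t(t-t')\int\chi_{n+1}F(u(t'))\dd x\dd t',\qquad n<M .
\end{equation}
We set $\Sigma_{M+1}=0$. By Lemma~\ref{lem:uniform}, $|\Sigma_{n+1}|\lesssim1$.

\begin{lemma}\label{lem:far}
Let $T'\ge t_n$ be admissible. Then, on $[0,t_n]$,
\[
 b_n=b^{\rm r}+\sigma_n\,z_{\Sigma_{n+1}}+O(\ell_n^{-3}).
\]
\end{lemma}

\begin{proof}
Drop the index $n$, and write $\Sigma=\Sigma_{n+1}$. Let $\zeta=u-V-\OO w$. Then
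\[
 i\partial_t\zeta=|D|\zeta+\vartheta^\flat\bigl(F(V+\zeta)-F(V)\bigr)+(1-\vartheta^\flat)\bigl(F(u)-F(V)\bigr)+\mathcal T,
\]
where
\[
 \mathcal T=\vartheta^\flat\bigl(F(u)-F(u-\OO w)\bigr)-\OO\bigl(F(\chi u)-F(\chi u-w)\bigr).
\]
Split $w=w^{\rm c}+w^{\rm o}$, where $w^{\rm c}$ is $w$ multiplied by a fixed bump that equals $1$ for $|x-x_n|\le3$ and vanishes for $|x-x_n|\ge10$. By \eqref{eq:b1}, $\norm{w^{\rm o}}_\A\lesssim c^NW^{9/16}$. If $w$ is replaced by $w^{\rm c}$, then $\mathcal T$ vanishes identically, because $u$ is odd and $\chi=\vartheta^\flat=1$ on the support of $w^{\rm c}$. Lemma~\ref{lem:uniform} and \eqref{eq:early} therefore give
\[
 \norm{\mathcal T}_\A\lesssim c^2\norm{w^{\rm o}}_\A\lesssim\ell^{-3}.
\]

Let $Z$ solve
\[
 i\partial_tZ=|D|Z+(1-\vartheta^\flat)\bigl(F(u)-F(V)\bigr),\qquad Z(0)=\sum_{n<m\le M}\OO\mathcal C_m .
\]
We claim that
\begin{equation}\label{eq:Z}
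 \norm{\tilde\vartheta Z-\sigma Z_\Sigma}_\A\lesssim\ell^{-3}.
\end{equation}
The part of the source that carries the factor $\vartheta_n-\vartheta^\flat$ is supported in $\Z'_\ell$. By Lemma~\ref{lem:zone}, it is $O(\ell^{-3})$ in $H^2$, and hence in $\A$.

The rest of the source and the datum are supported in $|x'|\ge\ell/4$. We evaluate their contribution for $|x|\le\ell/8$ by means of \eqref{eq:kernel}. For $j=0,1$ and $x'\ge\ell/4$,
\[
 |\partial_x^j\mathcal K_t(x\mp x')|\lesssim|x'|^{-2-j},\qquad
 \Bigl|\partial_x^j\Bigl(\mathcal K_t(x\mp x')-\frac{it}{\pi(x\mp\ell)^2}\Bigr)\Bigr|\lesssim\frac{1+|x'-\ell|}{\ell^{3+j}} .
\]
If $|e|+\ell|\partial_xe|\lesssim\ell^{-3}$ on $|x|\le\ell/8$, then $\norm{\tilde\vartheta e}_\A\lesssim\ell^{-3}$ by scaling. So it is enough to bound each error in this pointwise sense.
\begin{itemize}
\item Let $n<M$. On the support of $\chi_{n+1}$ we have $|x'-\ell|\lesssim\omega(x')$. By the second kernel bound and Lemma~\ref{lem:uniform}, the source $\OO(\chi_{n+1}F(u))$ and the datum $\OO\mathcal C_{n+1}$ contribute $\frac i\pi\Sigma(t)\mathsf p_n(x)+O(\ell^{-3})$. By the first kernel bound, $(1-\vartheta_{n+1})F(u)$ and the higher clusters contribute $O(\ell_{n+1}^{-2})$.
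\item Let $n=M$. Then $\omega\gtrsim\ell$ for $|x'|\ge\ell/4$, so $(1-\vartheta_M)F(u)$ contributes $O(\ell^{-3})$.
\item By Lemma~\ref{lem:weight} and \eqref{eq:V}, $\norm{(1-\vartheta_n)F(V)}_1\lesssim c_{n-1}\ell^{-2}$. This term contributes $O(c_{n-1}\ell^{-4})$.
\end{itemize}
This proves \eqref{eq:Z}. In particular $\norm{\tilde\vartheta Z}_\A\lesssim\ell^{-2}$.

The remainder $Y=\zeta-Z$ satisfies $\norm{Y(0)}_\A\lesssim c\ell^{-10}$ and
\[
 i\partial_tY=|D|Y+\vartheta^\flat\bigl(F(V+\tilde\vartheta Z+Y)-F(V)\bigr)+\mathcal T .
\]
Since $\tau\norm V_\A^2$ is small, a continuity argument gives $\norm Y_\A\lesssim\ell^{-2}$. The terms of degree at least two in $\tilde\vartheta Z+Y$ are then $O(c_{n-1}\ell^{-4})$. Comparison with \eqref{eq:Y} yields $\norm{Y-\sigma Y_\Sigma}_\A\lesssim\ell^{-3}$.

Finally, at $x=x_n+t$ we have $b_n-b^{\rm r}=u-w-V=\zeta+O(\norm{w^{\rm o}}_\infty)$, which proves the lemma.
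\end{proof}

\subsection{The recursion}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
The case $T'<t_n$ is covered by \eqref{eq:early}. Assume that $T'\ge t_n$.

\smallskip\noindent\emph{Step 1: The response of bubble $n$.}
Drop the index $n$. Put $z=z_{\Sigma_{n+1}}$, and let $\mu_n=\mu$ if $n=M$ and $\mu_n=0$ otherwise. By \eqref{eq:b1}, \eqref{eq:early} and Lemma~\ref{lem:far}, on $[0,t_n]$ we have $\dot\psi=(\mathsf M_{b^{\rm r}}+E')\psi$, where
\[
 E'h=\sigma\bigl(c\,z\,\overline h-2i\Re(\overline{b^{\rm r}}z)\,h\bigr)+O(c\,\ell^{-3})h,\qquad\norm{E'}\le\ell^{-2}.
\]
The propagator of $\mathsf M_{b^{\rm r}}$ is
\[
 \Phi(t,t')h=\{h,\psi^{\rm s}(t')\}\,\psi^{\rm u}(t)+\{\psi^{\rm u}(t'),h\}\,\psi^{\rm s}(t).
\]
Lemma~\ref{lem:ode} gives $|\ell^5\psi-\psi^{\rm s}|\lesssim\ell^{-2}e^\Gamma$. Insert this in Duhamel's formula, and use $e^{-\Gamma(t_n)}=\ell^{-3}e^{\Gamma(t_n)}$. We obtain
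\begin{equation}\label{eq:attn}
 \ell^5\psi(t_n)=\Lambda\,\psi^{\rm u}(t_n)+O\bigl(\ell^{-3}e^{\Gamma(t_n)}\bigr),\qquad
 \Lambda:=\mu_n\sigma+\int_0^{t_n}\{E'\psi^{\rm s},\psi^{\rm s}\}\dd t .
\end{equation}
By \eqref{eq:Lambda},
\[
 \Lambda=\sigma\bigl(\mu_n+\Lambda_n(\Sigma_{n+1})\bigr)+O(c\,\ell^{-3}).
\]
Define $a_n=\mathcal G\Lambda/\sigma$. Since $\ell^{-3}/\sigma\asymp1/x_n$, we have
\begin{equation}\label{eq:an}
 a_n=\mathcal G_n\bigl(\mu_n+\Lambda_n(\Sigma_{n+1})\bigr)+O(c_n^{-\infty}).
\end{equation}
For $t\ge t_n$, apply Lemma~\ref{lem:ode} to \eqref{eq:rough}, starting from \eqref{eq:attn}. With \eqref{eq:us} and \eqref{eq:gamma}, this gives
\[
 \psi(t)=\ell^{-5}e^{\gamma\tau}\bigl(\Lambda\Psi(t)+O(c^{-40}|\Lambda|+\ell^{-3})\bigr)
 =a_n\Psi(t)+O\bigl(c^{-40}|a_n|+c^{-\infty}\bigr).
\]
For $t\le t_n$, both $\psi$ and $a_n\Psi$ are $O(\ell^{-3})$. This proves \eqref{eq:shape}, and \eqref{eq:an} gives the formula for $a_M$.

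\smallskip\noindent\emph{Step 2: The signal of bubble $n+1$.}
Let $n<M$. We now work at level $n+1$, and write $c=c_{n+1}$ and $a=a_{n+1}$. Since $T'>3\tau_{n+1}$, estimates \eqref{eq:shape} and \eqref{eq:Psi} show that $|a|\lesssim c^{-K}$ and $W\lesssim a^2+O(c^{-\infty})$. By the choice of $K$,
\[
 c^NW^{17/16}\lesssim c^{-40}a^2+O(c^{-\infty}).
\]
By \eqref{eq:shape} and Lemma~\ref{lem:background},
\[
 J(\psi,b)=a^2J(\Psi,b^0)+O(c^{-37}a^2+c^{-\infty}).
\]
Compare the equation $i\partial_tw=Lw+\mathcal L_Uw+\mathcal N$ with \eqref{eq:wmodel}. Using \eqref{eq:b2}, \eqref{eq:b3} and \eqref{eq:Lfun}, we get
\[
 \norm{w-a^2\mathsf w}_-\lesssim c^{-36}a^2+O(c^{-\infty}).
\]
Next, Lemma~\ref{lem:zone} gives $\int\chi F(u)=\int F(\chi u)+O(c^{-\infty})$, and
\[
 F(\chi u)=F(U)+\mathcal L_Uw+\mathcal N .
\]
By \eqref{eq:osc} and Lemma~\ref{lem:background}, $\int F(U)=O(c^{-\infty})$. Substituting in \eqref{eq:Sigma}, and using \eqref{eq:cluster}, \eqref{eq:b3} and \eqref{eq:Lfun}, we arrive at
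\[
 \Sigma_{n+1}=a^2\,\Sigma_{n+1}^0+O(c^{-30}a^2+c^{-\infty}).
\]
The functional $\Lambda_n$ has norm $O(c_n)$. Hence \eqref{eq:rec} follows from \eqref{eq:an}.
\end{proof}

\section{Non-uniqueness}\label{sec:proof}

We now select the seed $\mu$ by a shooting argument and pass to the limit $M\to\infty$.

Fix $M$, and let $T^*(\mu)$ be the largest admissible time for $u^{M,\mu}$. Set
\[
 \mathcal H(\mu)=\max_{1\le n\le M}\ \max_{[0,T^*(\mu)]}c_n^K|\psi_n|\le2 .
\]
By Lemma~\ref{lem:uniform}, the condition $|u|\le1$ is never the first to fail. Hence $T^*(\mu)=1$ whenever $\mathcal H(\mu)<2$.

The function $\mathcal H$ is continuous. Indeed, on any interval on which the conditions for admissibility are strict, they persist for nearby values of $\mu$, and each $\psi_n$ depends continuously on $\mu$. If $\mathcal H(\mu)<2$, apply this on $[0,1]$. If $\mathcal H(\mu)=2$, apply it on intervals ending just before the value $2$ is first reached.

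\begin{lemma}\label{lem:shoot}
There is $\mu_M\in(0,1)$ such that $T^*(\mu)=1$ for $0\le\mu\le\mu_M$ and, for $1\le n\le M$,
\[
 |a_n|\le c_{n+1}^{-2K-20}\quad\text{if }\mu=0,\qquad
 |a_n|>c_n^{-2K-20}\quad\text{if }\mu=\mu_M .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, \eqref{eq:nu} and $\mathcal G_n=c_{n+1}^{2K+12}$,
\begin{equation}\label{eq:imply}
 |a_{n+1}|\le c_{n+1}^{-2K-20}\quad\Longrightarrow\quad|a_n|\le c_{n+1}^{-2K-20}\le c_n^{-2K-20}.
\end{equation}
If $\mu=0$, then $a_M=O(c_M^{-\infty})$ as soon as it is defined. Downward induction gives the stated bound at every level with $t_n\le T^*(0)$. The remaining levels have $\psi_n=O(c_n^{-\infty})$. Thus $\mathcal H(0)<1$ and $T^*(0)=1$.

On the other hand, $\mathcal H(1)=2$. Otherwise we would have $T^*(1)=1$, and then $|\psi_M(1)|\asymp\mathcal G_M$, which is impossible.

Let $\mu_M$ be the smallest $\mu$ with $\mathcal H(\mu)=1$, and consider this value of $\mu$. For $n\ge2$ we have $|a_{n-1}|\le1$. So \eqref{eq:rec} and \eqref{eq:nu} give $a_n^2\lesssim c_n^{-2K-1}$, and therefore $c_n^K|\psi_n|<1$ on $[0,1]$. The maximum defining $\mathcal H$ is thus attained at the first level, and $|a_1|\asymp c_1^{-K}$. By \eqref{eq:imply}, no level can then satisfy $|a_n|\le c_n^{-2K-20}$.
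\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The scaling $u\mapsto T^{-1/2}u(t/T,x/T)$ preserves odd solutions, and $\norm{u_0}_{H^s}\to0$ as $c_0\to\infty$. So we may assume that $T=1$.

We first prove compactness. By Lemma~\ref{lem:uniform}, the family
\[
 \{u^{M,\mu}:\ M\ge1,\ 0\le\mu\le\mu_M\}
\]
is bounded in $C([0,1];H^{s'})$. By the equation, it is also bounded in $C^1([0,1];H^{s'-1})$. Lemma~\ref{lem:weight}, with the weight $1-\vartheta(x/R)$, shows that the mass in $|x|\ge R$ tends to zero as $R\to\infty$, uniformly over the family. The Rellich and Arzel\`a--Ascoli theorems now show that the family is relatively compact in $C([0,1];H^s)$.

Every limit along a sequence $M\to\infty$ is odd, conserves mass and has the datum $u_0$. Since $H^s\subset L^6$, we may pass to the limit in Duhamel's formula. Each limit is therefore a solution of \eqref{eq:main}, for every $\alpha$, and has properties (i) and (ii).

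It remains to distinguish the limits. For $v\in L^2$ let
\[
 \Theta_n(v)=\bigl\lVert(|\chi_nv|-1)_+\bigr\rVert_2 .
\]
This functional is continuous on $L^2$. For a member $u$ of the family and $n\le M$, we have $|\chi_nu-\phi_n|\le1$, so $(|\chi_nu|-1)_+\le|\phi_n|$. Moreover $|\chi_nu|-1\ge c_n$ on an interval of length $2|\psi_n|^2$. Hence
\[
 \Theta_n(u(t))\asymp c_n|\psi_n(t)| .
\]
Combine this with \eqref{eq:Psi}, \eqref{eq:shape} and Lemma~\ref{lem:shoot}. For $n\le M$ and $3\tau_n\le t\le1$, we obtain
\begin{equation}\label{eq:gap}
 \Theta_n\bigl(u^{M,0}(t)\bigr)\le c_n^{-2K-21},\qquad
 \Theta_n\bigl(u^{M,\mu_M}(t)\bigr)\ge c_n^{-2K-20}.
\end{equation}
Thus a limit of $u^{M,0}$ and a limit of $u^{M,\mu_M}$ differ at every time $3\tau_n$. This proves (iii).

Finally, let $\theta\in[c_1^{-2K-21},c_1^{-2K-20}]$. By \eqref{eq:gap} and the intermediate value theorem, for each $M$ there is $\mu\in[0,\mu_M]$ with $\Theta_1(u^{M,\mu}(1))=\theta$. A subsequential limit is a solution with datum $u_0$ and with $\Theta_1(u(1))=\theta$. Different values of $\theta$ give different solutions, so there are uncountably many.
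\end{proof}

\end{document}
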